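\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Divergence of the Specific Heat and the Bound $\nu\le1$\\ for the $\Phi^4_2$ Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the continuum $\Phi^4$ measure on the plane at its critical point and in the symmetric phase, with no restriction on the coupling constant. Let $t$ be the distance of the mass parameter from its critical value.
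First, we prove that the specific heat is at least $c\log(1/t)$, and that the critical energy correlation is at least $c|x|^{-2}$.
Second, we prove that the mass gap is at least $t^{1+o(1)}$ and that the susceptibility is at most $Ct^{-2}$.
The bounds on the specific heat, the energy correlation and the gap have the exponents of the planar Ising model.
The proof uses reflection inequalities to bound a Kac average of the stress tensor by the gradient of the energy density. Lorentz boosts show that one fixed averaging range is accurate at all distances.
\end{abstract}

\tableofcontents

\section{Introduction}

Universality predicts that the $\Phi^4_2$ field theory has the critical behavior of the planar Ising model. Two basic features of Onsager's solution \cite{Ons} are a specific heat of order $|\log|T-T_c||$ and a correlation length of order $|T-T_c|^{-1}$. The $\Phi^4_2$ model has been known to have a phase transition since the work of Glimm, Jaffe and Spencer \cite{GJS}, but it has no known exact solution and no small parameter at its critical point. To our knowledge, it has remained open whether its specific heat diverges, and whether its correlation length is bounded by any power of the distance to the critical point.

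We answer both questions (Theorems~\ref{thm:heat} and~\ref{thm:gap}), with bounds that agree with Onsager's exponents. The proofs compare the energy density with the stress tensor. The stress tensor generates translations, and this prevents its two-point function from decaying faster than $|x|^{-4}$ at criticality. Its off-diagonal component is $\partial_1\phi\,\partial_2\phi$. With respect to a horizontal line, the first factor is even and the second is odd, exactly as in $\phi\,\partial_2\phi=\frac12\partial_2(\phi^2)$. After $\phi$ is averaged over a fixed range, reflection inequalities bound correlations of the first product by those of the second. The resulting derivative is what turns a lower bound $|x|^{-4}$ for the stress tensor into a lower bound $|x|^{-2}$ for the energy.

\paragraph{Organization of the paper.}
In the rest of this section we introduce the measure, give the results, and compare them with earlier work. Section~\ref{sec:prelim} collects regularity properties and correlation inequalities. Section~\ref{sec:stress} studies the averaged stress tensor, and Section~\ref{sec:compare} compares it with the energy density. Section~\ref{sec:critical} combines these estimates to prove Theorems~\ref{thm:heat} and~\ref{thm:gap}.

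\subsection{The $\Phi^4_2$ measure and its critical point}

Fix $\lambda>0$, and for $\sigma\in\R$ put $P(u)=\lambda u^4+\frac12\sigma u^2$. Let $G_0$ be the kernel of $(1-\Delta)^{-1}$ on $\R^2$. All Wick products are taken with respect to $G_0$. For a rectangle $\Lambda$, let $\mu^D_\Lambda$ be the Dirichlet free field of mass one in $\Lambda$, and set
\[
 d\mu_{\sigma,\Lambda}=Z^{-1}\exp\Bigl(-\int_\Lambda\wick{P(\phi)}\,dx\Bigr)d\mu^D_\Lambda .
\]
The $\Phi^4_2$ measure $\mu_\sigma$ is the limit as $\Lambda\uparrow\R^2$. We write $\av{\cdot}=\av{\cdot}_\sigma$ for its expectation and $\av{X;Y}=\av{XY}-\av X\av Y$.

The two-point function $G(x)=\av{\phi(0)\phi(x)}$ is radial, and we also write it as $G(|x|)$. The \emph{energy density} is $\eps(x)=\wick{\phi^2}(x)$. The mass gap, susceptibility and specific heat are
\[
 m(\sigma)=-\lim_{r\to\infty}\frac{\log G(r)}r,\qquad
 \chi(\sigma)=\int_{\R^2}G(x)\,dx,\qquad
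 \mathcal C(\sigma)=\int_{\R^2}\av{\eps(0);\eps(x)}\,dx .
\]
Both integrands are nonnegative and locally integrable. The function $m$ is nondecreasing, positive for large $\sigma$, and zero for very negative $\sigma$ \cite[Chapters 16 and 18]{GJ}. Hence
\[
 \sigma_c=\inf\{\sigma:m(\sigma)>0\}
\]
is finite. Unless stated otherwise, $\sigma=\sigma_c+t$ with $0\le t\le1$. Positive constants $c,C$ may depend on $\lambda$ but never on $t$.

\subsection{Main results}

\subsubsection{The energy correlation and the specific heat}

In the critical Ising model the truncated energy correlation is of order $|x|^{-2}$, and its integral produces the logarithm in the specific heat. Our first result is the corresponding lower bound.

\begin{theorem}[Logarithmic divergence]\label{thm:heat}
There is $c>0$ such that, for $0\le t\le1$,
\begin{equation}\label{eq:energy}
 \av{\eps(0);\eps(x)}_{\sigma_c+t}\ge\frac c{|x|^2}
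 \qquad\text{whenever }1\le|x|\le c\,t^{-1/2}.
\end{equation}
For $t=0$ this holds for all $|x|\ge1$, so $\mathcal C(\sigma_c)=\infty$. For all small $t>0$,
\begin{equation}\label{eq:heat}
 \mathcal C(\sigma_c+t)\ge c\log\frac1t,\qquad
 \av{\eps(0)}_{\sigma_c}-\av{\eps(0)}_{\sigma_c+t}\ge c\,t\log\frac1t .
\end{equation}
\end{theorem}

\subsubsection{The correlation length and the susceptibility}

The exponents $\nu$ and $\gamma$ are defined by $m=t^{\nu+o(1)}$ and $\chi=t^{-\gamma+o(1)}$, if they exist. The classical bounds of Glimm and Jaffe \cite{GJ74} read $\nu\ge\frac12$ and $\gamma\ge1$. Our second result gives $\nu\le1$ and $\gamma\le2$.

\begin{theorem}[Opening of the gap]\label{thm:gap}
For every $\delta>0$ and $p\ge2$ there are positive constants $c_\delta,C_p,C$ such that, for $0<t\le1$ and $r>0$,
\[
 m(\sigma_c+t)\ge c_\delta\,t^{1+\delta},\qquad
 G(r)\le C_p\,(tr)^{-p},\qquad
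 \chi(\sigma_c+t)\le C\,t^{-2}.
\]
\end{theorem}

\begin{remark}
If universality holds, the orders in Theorem~\ref{thm:heat} and the bound $\nu\le1$ cannot be improved. The predicted value of $\gamma$ is $7/4$. We do not prove the matching bounds in the opposite direction, and we do not treat $\sigma<\sigma_c$.
\end{remark}

The main difficulty is that the comparison with the energy deteriorates as the averaging range tends to zero, whereas the Ward identity holds only in that limit. We therefore need one range for which the averaging error is small at every distance. The error has spin two, so a Lorentz boost converts a bound at distance one into a scale-invariant bound at all larger distances (Proposition~\ref{prop:boost}).

\subsection{Relation to previous work}

The critical point of $\Phi^4_2$ was studied by Glimm and Jaffe \cite{GJ74} and by McBryan and Rosen \cite{MR}, who obtained mean-field bounds and the vanishing of the mass. Sokal \cite{Sok} bounded the specific heat of Ising and $\varphi^4$ ferromagnets from above by the bubble diagram. The inequality of Aizenman and Graham \cite{AG} gives upper bounds on the susceptibility when the bubble is controlled, but in two dimensions the infrared bound is too weak to yield a power law in this way. Bauerschmidt and Dagallier \cite{BD} proved a log-Sobolev inequality whenever the susceptibility is finite, and with Weber \cite{BDW} they deduced uniqueness of the invariant measure of the dynamics in that regime.

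Ising critical behavior is known for weak perturbations of the solvable lattice model, by work of Pinson and Spencer \cite{Spe}, of Giuliani, Greenblatt and Mastropietro \cite{GGM}, and in the recent preprint \cite{OAI}. Without a smallness assumption, Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW} proved that boundary correlations of critical finite-range models are asymptotically Pfaffian. These results do not apply to $\Phi^4_2$.

The reflection inequalities we use are due to Messager and Miracle-Sol\'e \cite{MMS}, Schrader \cite{Sch} and Hegerfeldt \cite{Heg}. Duminil-Copin and Panis \cite{DCP} used reflections to bound critical spin correlations from below. The Ward identity in Proposition~\ref{prop:ward} is a version of one proved by Duch \cite{Duch}, who also replaces the mollified stress tensor by a local observable through integration by parts. We include proofs because we need a quantitative form of this replacement. The monotonicity in Proposition~\ref{prop:boost}(b) is the mechanism of Zamolodchikov's $c$-theorem \cite{Zam}, in the spectral form of Cappelli, Friedan and Latorre \cite{CFL}. Lemma~\ref{lem:ursell} is the four-point case of a theorem of Camia, Jiang and Newman \cite{CJN}, and we give a short direct proof of that case.

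\section{Regularity and correlation inequalities}\label{sec:prelim}

\subsection{Standard properties of the measure}

We use the following facts from \cite[Chapters 6, 11 and 12]{GJ}; see also \cite{GJ75,Sim}.

\begin{enumerate}
\item[(F1)] The measure $\mu_\sigma$ is even, reflection positive, and invariant under all isometries of $\R^2$. For $j\le3$ and $g\in C_c^\infty$, the Wick power $\wick{\phi^j}(g)$ is the limit of its mollified versions in every $L^p(\mu_\sigma)$, $p<\infty$. Mixed moments of these variables are the limits of their finite-volume counterparts.
\item[(F2)] For $j\le3$ and real $g$, with $C$ uniform for $\sigma$ in compact sets,
\[
 \av{\exp\wick{\phi^j}(g)}\le\exp\bigl(C\|g\|_1+C\|g\|_4^4\bigr).
\]
In particular, $\wick{\phi^j}(g)$ extends to compactly supported $g\in L^4$.
\item[(F3)] For $h\in C_c^\infty$ and every polynomial $F$ in these Wick powers,
\[
 \av{\partial_hF}=\av{F\,A_h},\qquad A_h=\phi((1-\Delta)h)+\wick{P'(\phi)}(h),
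\]
where $\partial_h$ is the derivative in the direction $h$.
\item[(F4)] Let $\Theta(x_1,x_2)=(x_1,-x_2)$. The form $(\widehat F,\widehat{F'})=\av{\overline{\Theta F}\,F'}$ on polynomials in $\phi$ supported in $\{x_2>0\}$ defines a Hilbert space $\mathcal H$. There are commuting self-adjoint operators $\mathsf P_\pm\ge0$ such that the translation $\tau_x$, for $x_2\ge0$, acts on $\mathcal H$ as
\[
 e^{-w\mathsf P_+-\bar w\mathsf P_-},\qquad w=w(x)=x_2+ix_1 .
\]
\end{enumerate}
The positivity of $\mathsf P_\pm$ is the relativistic spectrum condition. By (F4), $G(r)$ and $\av{\eps(0);\eps(re_2)}$ are Laplace transforms of positive measures. They are therefore nonincreasing, and $G$ is positive, smooth and log-convex.

\subsection{Local representatives of Wick products}

For a bounded set $U$, write $X\simeq X'$ \emph{in $U$} if $\av{XY}=\av{X'Y}$ for every polynomial $Y$ in Wick powers whose test functions vanish on $U$. Say that $X$ has \emph{size at most $M$ in $U$, with $n$ factors}, if
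\[
 X=\int\prod_{i}\wick{\phi^{j_i}}(g_i)\,d\pi,\qquad \int\prod_i\|g_i\|_4\,d|\pi|\le M .
\]
Here $\pi$ is a complex measure on products of at most $n$ factors, with $1\le j_i\le3$ and real $g_i$ supported in $U$. The empty product is allowed. By (F2), all moments of $X/M$ are bounded in terms of $n$ and $U$.

If $X_1,\dots,X_N$ have size at most $M$ in disjoint discs of radius $\frac12$, with six factors, then
\begin{equation}\label{eq:product}
 \|X_1\cdots X_N\|_{L^2(\mu_\sigma)}\le(CM)^N .
\end{equation}
Indeed, by Minkowski's inequality we may assume that each $X_l$ is a single product with all $\|g_i\|_4=1$. Applying $u^2\le e^u+e^{-u}$ to every factor gives at most $2^{6N}$ terms $\exp\sum_{j\le3}\wick{\phi^j}(f_j)$, with $\|f_j\|_1+\|f_j\|_4^4\le CN$. H\"older's inequality and (F2) bound each expectation by $e^{CN}$.

Let $k$ be the product of $G_0$ with a smooth radial cutoff that equals one near $0$ and is supported in $B(0,\frac18)$. Then $(1-\Delta)k=\delta_0-k_0$, and both $k_0$ and $k_1=(k-G_0)*k_0$ are smooth and radial. For $a=(a_1,\dots,a_n)$ and nonempty $I\subset\{1,\dots,n\}$, put
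\[
 U_I(a)=-\wick{P^{(|I|)}(\phi)}\Bigl(\prod_{i\in I}k(a_i-\cdot)\Bigr)+
 \begin{cases}(k_0*\phi)(a_i),&I=\{i\},\\ k_1(a_i-a_j),&I=\{i,j\},\\0,&|I|\ge3.\end{cases}
\]
Let $W_n(a)$ be the sum, over all partitions of $\{1,\dots,n\}$, of the product of $U_I(a)$ over the blocks $I$.

\begin{lemma}\label{lem:local}
The variables $W_n(a)$ and $W_n(a)-W_n(a')$ have sizes at most $C_n$ and $C_n|a-a'|^{1/8}$, with $n$ factors, in the $\frac18$-neighborhood of the points involved. For $f_i\in C_c^\infty$,
\begin{equation}\label{eq:replace}
 \wick{\phi(f_1)\cdots\phi(f_n)}\simeq\int f_1(a_1)\cdots f_n(a_n)\,W_n(a)\,da
\end{equation}
in the $\frac18$-neighborhood of their supports. The function $w_n(a)=\av{\wick{\phi(a_1)\cdots\phi(a_n)}}=\av{W_n(a)}$ is $C^1$.
\end{lemma}

\begin{proof}
The size bounds follow from H\"older's inequality, since $k\in L^{16}$ and $\|k(\cdot+v)-k\|_{16}\le C|v|^{1/8}$.

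Let $h=k*f$. By (F3), $(\partial_h-A_h)F\simeq0$ for every $F$. Hence, as formal power series in $z$,
\[
 F\simeq e^{z(\partial_h-A_h)}F=F(\phi+zh)\exp\Bigl(-\int_0^zA_h(\phi+z'h)\,dz'\Bigr).
\]
Take $F=\wick{e^{z\phi(f)}}$. Since $(1-\Delta)h=f-k_0*f$ and $k-G_0=-G_0*k_0$, we obtain
\[
 \wick{e^{z\phi(f)}}\simeq\exp\Bigl(z\phi(k_0*f)+\frac{z^2}2\int f\,(k_1*f)-\sum_{j=1}^4\frac{z^j}{j!}\wick{P^{(j)}(\phi)}(h^j)\Bigr).
\]
Comparing coefficients and polarizing gives \eqref{eq:replace}. In particular, every $w_n$ is continuous.

Finally, (F3) gives
\[
 (1-\Delta_b)\,w_{n+1}(a,b)=-\av{\wick{\phi(a_1)\cdots\phi(a_n)}\ \wick{P'(\phi)}(b)} .
\]
By Wick's theorem, the right side is a sum of continuous functions multiplied by products of the $G_0(a_i-b)$. It is thus a continuous function of $a$ with values in $L^4_{\rm loc}(db)$. Elliptic regularity shows that $\nabla_bw_{n+1}$ is jointly continuous, and $w_{n+1}$ is symmetric.
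\end{proof}

By mollification and Wick's theorem, \eqref{eq:replace} extends to products of Wick powers. All correlation functions are polynomials in the $w_n$ and $G_0$. They are locally integrable and continuous at noncoincident points, and $G(r)\le C\log(2+1/r)$.

\subsection{Correlation inequalities}

The measure $\mu_\sigma$ is a limit of nearest-neighbor lattice fields, which are in turn limits of ferromagnetic Ising models \cite{SG,Sim}. The Griffiths inequalities imply that the correlation functions of $\phi$ increase with $\Lambda$ and decrease with $\sigma$. Exchanging the two monotone limits shows that they are right-continuous in $\sigma$ when tested against nonnegative functions. The Griffiths and Lebowitz inequalities give
\begin{equation}\label{eq:leb}
 0\le\av{\phi(a)\phi(b);\phi(y)\phi(z)}\le G(a-y)G(b-z)+G(a-z)G(b-y).
\end{equation}
In finite volume, $-\partial_\sigma\av F=\frac12\int_\Lambda\av{\eps(x);F}\,dx$. For $F=\phi(y)\phi(z)$ or $F=\eps(0)$ the integrand is nonnegative. Smearing $F$ and applying Fatou's lemma therefore gives
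\begin{equation}\label{eq:deriv}
 \av F_{\sigma_1}-\av F_{\sigma_2}\ge\frac12\int_{\sigma_1}^{\sigma_2}\!\int_{\R^2}\av{\eps(x);F}_\sigma\,dx\,d\sigma,\qquad\sigma_1<\sigma_2 .
\end{equation}

We also need the bound of Glimm and Jaffe,
\begin{equation}\label{eq:chi-lower}
 \chi(\sigma_c+t)\ge1/t .
\end{equation}
To recall the argument, let $\sigma_0>\sigma_c$ and $0<\kappa<m(\sigma_0)$, and put
\[
 N_\Lambda(\sigma)=\sup_x\int e^{\kappa|x-y|}\av{\phi(x)\phi(y)}_{\sigma,\Lambda}\,dy,\qquad N_0=\int e^{\kappa|x|}G_{\sigma_0}(x)\,dx .
\]
The finite-volume form of \eqref{eq:leb} gives $N_\Lambda(\sigma)\le N_0+\int_\sigma^{\sigma_0}N_\Lambda^2$ for $\sigma<\sigma_0$. Thus $N_\Lambda(\sigma)$ is bounded in $\Lambda$ for $\sigma>\sigma_0-1/N_0$, and $\sigma_c\le\sigma_0-1/N_0$. Now let $\kappa\downarrow0$.

Call a test function \emph{admissible} if it is nonnegative on $\{x_2>0\}$ and is either even or odd under $\Theta$. Let $\mathcal K$ be the set of polynomials with nonnegative coefficients in the variables $\phi(f)$, $f$ admissible. It is closed under sums and products, and it contains $\phi(f)$ whenever $f\ge0$ is supported in $\{x_2>0\}$. The reflection inequalities \cite{MMS,Sch,Heg} state that
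\begin{equation}\label{eq:mms}
 \av F\ge0\qquad\text{for all }F\in\mathcal K .
\end{equation}
On a symmetric lattice, this is the first Griffiths inequality for the variables $\phi(x)\pm\phi(\Theta x)$.

\begin{lemma}\label{lem:ursell}
Let $A$ be a set of four points, let $y,z$ be two further points, and write $\phi_B=\prod_{u\in B}\phi(u)$. Then
\begin{equation}\label{eq:ursell}
 \av{\phi_A;\phi(y)\phi(z)}\le\sum_{B\subset A,\ |B|=2}\av{\phi_{A\setminus B}}\,\av{\phi_B;\phi(y)\phi(z)} .
\end{equation}
\end{lemma}

\begin{proof}
The inequality is multilinear, so by \cite{SG} we may assume that $\phi$ is an Ising ferromagnet on a finite graph. We use the random current identities of \cite{Aiz}. Let $\mathbf P^S$ be the law of the sum of two independent currents with sources $S$ and $\varnothing$. By the switching lemma, the left side equals $\av{\phi_S}\mathbf P^S[y\not\leftrightarrow z]$, with $S=A\cup\{y,z\}$. On this event the clusters of $y$ and $z$ contain odd numbers $i$ and $j$ of points of $A$. Split the left side accordingly as $N_{11}+N_{31}+N_{13}$.

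For a vertex set $D$, let $\pi_v(D)=\av{\phi(v)\phi(z)}\,\mathbf P^{\{v,z\}}[\text{the cluster of $z$ is }D]$. Let $\av{\cdot}_{D^c}$ be the model with $D$ deleted, with spins in $D$ set to zero. Conditioning on the cluster of $z$ gives
\[
 N_{11}+N_{31}=\sum_{v\in A}\sum_D\pi_v(D)\,\av{\phi(y)\phi_{A\setminus v}}_{D^c}.
\]
A four-point function equals the sum over its three pairings, minus twice the weight of the event that all four sources are connected. Applying this in $D^c$ gives
\[
 N_{11}+3N_{31}=\sum_{\substack{u,v\in A\\u\ne v}}\sum_D\pi_v(D)\,\av{\phi(y)\phi(u)}_{D^c}\,\av{\phi_{A\setminus\{u,v\}}}_{D^c}.
\]
The last factor is at most $\av{\phi_{A\setminus\{u,v\}}}$. The same conditioning shows that $\sum_D\pi_v(D)\av{\phi(y)\phi(u)}_{D^c}$ and the term with $u,v$ exchanged add up to $\av{\phi(u)\phi(v);\phi(y)\phi(z)}$. Hence $N_{11}+3N_{31}$ is at most the right side of \eqref{eq:ursell}. By symmetry, so is $N_{11}+3N_{13}$. Average the two bounds.
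\end{proof}

\section{The averaged stress tensor}\label{sec:stress}

Fix a smooth radial probability density $\rho$ supported in the unit disc. For $0<s\le\frac18$, put $\rho_s=s^{-2}\rho(\cdot/s)$ and $\phi_s=\rho_s*\phi$, and define
\[
 T_s=\bigl((\partial_2-i\partial_1)\phi_s\bigr)^2,\qquad
 S_s=\partial_1\phi_s\,\partial_2\phi_s=-\tfrac12\operatorname{Im}T_s .
\]
The field $T_s$ has spin two: replacing $\phi(w)$ by $\phi(e^{i\beta}w)$ multiplies $T_s(0)$ by $e^{2i\beta}$. In particular, $\av{T_s}=0$. Also $\overline{\Theta T_s(x)}=T_s(\Theta x)$. Throughout this section, $(R,\omega)$ denotes either
\[
 (T_s,\,1)\qquad\text{or}\qquad(T_s-T_{s'},\,s^{1/8}),\quad 0<s'\le s,
\]
and the constants do not depend on $s$ or $s'$.

\subsection{An operator bound at unit distance}

\begin{lemma}\label{lem:unit}
There is a self-adjoint operator $\mathsf A$ on $\mathcal H$ with $\|\mathsf A\|\le C\omega$ such that
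\[
 \av{\overline{\Theta\tau_{e_2}F}\;R(0)\;\tau_{e_2}F'}=(\widehat F,\mathsf A\widehat{F'})
\]
for all polynomials $F,F'$ supported in $\{x_2>0\}$.
\end{lemma}

\begin{proof}
\emph{A local representative.} We first find $X$, of size at most $C\omega$ with six factors, such that $R(0)\simeq X$ in $B(0,\frac12)$. Write $T_s(0)=\phi(f_s)^2$ and $h_s=k*f_s$. A quarter turn multiplies $f_s$ and $h_s$ by $\pm i$, so
\[
 \int f_s\,(G_0*f_s)=\int f_s\,(k_1*f_s)=\int h_s^2=0 .
\]
Lemma~\ref{lem:local} with $n=2$ therefore gives
\begin{equation}\label{eq:first}
 T_s(0)\simeq\bigl(\phi(k_0*f_s)-\wick{P'(\phi)}(h_s)\bigr)^2-12\lambda\wick{\phi^2}(h_s^2).
\end{equation}
The function $h_s$ is a mollified first derivative of $k$, supported in $B(0,\frac14)$. Hence
\begin{equation}\label{eq:hs}
 |h_s(u)|\le C|u|^{-1},\qquad|h_s(u)-h_{s'}(u)|\le C\min\{|u|^{-1},s|u|^{-2}\}.
\end{equation}

Expand the square in \eqref{eq:first} by Wick's theorem and apply Lemma~\ref{lem:local} again. This replaces the square by a linear combination of terms
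\[
 \iint g_s(u)\,g'_s(v)\,G_0(u-v)^l\,W_n(u,\dots,u,v,\dots,v)\,du\,dv,
\]
with $l\le3$, $n\le6$ and $g_s,g_s'\in\{h_s,k_0*f_s\}$. By \eqref{eq:hs}, $\|g_s\|_{3/2}\le C$ and $\|g_s-g_{s'}\|_{3/2}\le Cs^{1/3}$. By Young's inequality, each term has size at most $C$, and its increment from $s'$ to $s$ has size at most $Cs^{1/3}$.

Since $\int h_s^2=0$, the remaining term satisfies
\[
 \wick{\phi^2}(h_s^2)\simeq\int h_s(u)^2\bigl(W_2(u,u)-W_2(0,0)\bigr)\,du .
\]
The right side has size at most $C\int_{|u|<1}|u|^{1/8-2}\,du$. Its increment has size at most
\[
 C\int\min\{|u|^{-2},s|u|^{-3}\}\,|u|^{1/8}\,du\le Cs^{1/8}.
\]
This constructs $X$.

\emph{Multiple reflections.} We use the standard iteration of \cite[Section 10.5]{GJ}. Define $\mathcal AF=R(e_2)\,\tau_{2e_2}F$. Since $\overline{\Theta R(e_2)}=R(-e_2)$, this map is symmetric for the form in (F4). For $N$ a power of two, repeated use of Cauchy--Schwarz gives
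\[
 \|\widehat{\mathcal AF}\|\le\|\widehat F\|^{1-1/N}\,(\widehat F,\widehat{\mathcal A^{2N}F})^{1/2N}.
\]
The last inner product is the expectation of $\overline{\Theta F}\,\tau_{4Ne_2}F\prod_{j=1}^{2N}R((2j-1)e_2)$. Replace the factors $R$, one at a time, by translates of $X$. By \eqref{eq:product}, the expectation is at most $\|F\|_{L^4}^2(C\omega)^{2N}$. Letting $N\to\infty$ gives $\|\widehat{\mathcal AF}\|\le C\omega\|\widehat F\|$. Thus $\mathcal A$ induces the required operator.
\end{proof}

\subsection{Boosts and bounds at all distances}

For $r\ge2$, define
\[
 \mathsf c_R(r)=r^4\av{R(0)R(re_2)}=r^4\bigl\|\widehat{R(re_2/2)}\bigr\|^2 .
\]

\begin{proposition}\label{prop:boost}
Let $d\ge1$.
\begin{enumerate}
\item[(a)] If $y,z$ lie on opposite sides of a line through $x$, at distance at least $d'>d$ from it, then
\[
 |\av{R(x)\phi(y)\phi(z)}|\le C\omega\,d^{-2}\,G(2d'-2d).
\]
\item[(b)] The function $\mathsf c_R$ is nonincreasing on $[2,\infty)$, and $\mathsf c_R\le C\omega^2$.
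\item[(c)] If $y,z$ lie on the same side of a line through $x$, at distance at least $2d$ from it, then
\[
 |\av{R(x)\phi(y)\phi(z)}|\le\mathsf c_R(2d)^{1/2}\,d^{-2}\,G(2d).
\]
\item[(d)] For $r\ge2$, we have $|\av{S_s(0)S_s(re_1)}|\ge c\,r^{-4}\,\mathsf c_{T_s}(2r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A rotation changes $R$ only by a phase. In (a) and (c) we may therefore take $x=0$ and the line $\{x_2=0\}$.

\emph{(a)} For $w,w'$ with positive real parts, define
\[
 \mathsf v(w,w')=e^{-(w-\kappa)\mathsf P_+-(w'-\kappa)\mathsf P_-}\widehat{\phi(\kappa e_2)},
\]
which does not depend on the choice of small $\kappa>0$. By the K\"all\'en--Lehmann representation,
\[
 \|\mathsf v(w,w')\|^2=\int e^{-2p_+\operatorname{Re}w-2p_-\operatorname{Re}w'}\,\nu_\phi(dp),\qquad G(r)=\int e^{-r(p_++p_-)}\,\nu_\phi(dp),
\]
where $\nu_\phi$ is invariant under the boosts $(p_+,p_-)\mapsto(\zeta p_+,p_-/\zeta)$, $\zeta>0$.

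Suppose that $y_2\le-d'$ and $z_2\ge d'$, and put $u=-w(y)$ and $w=w(z)$. Both have real part greater than $d$. Hence
\[
 f(\zeta)=\Bigl(\mathsf v\bigl(\overline{\zeta u}-1,\ \overline{\bar u/\zeta}-1\bigr),\ \mathsf A\,\mathsf v\bigl(\zeta w-1,\ \bar w/\zeta-1\bigr)\Bigr)
\]
is analytic in a complex neighborhood of the interval $[1/d,1]$. For $\zeta=e^{i\beta}$ with small real $\beta$, Lemma~\ref{lem:unit} identifies $f(\zeta)$ with the three-point function in which $y$ and $z$ have been rotated by $\beta$. Rotation invariance gives $\zeta^2f(\zeta)=f(1)$ on this arc, and hence on the interval. Thus $f(1)=d^{-2}f(1/d)$. Since $dz_2-1\ge d(z_2-d)$, boost invariance gives
\[
 \|\mathsf v(w/d-1,\,d\bar w-1)\|^2\le\int e^{-2(z_2-d)(p_+/d+dp_-)}\,\nu_\phi(dp)=G(2z_2-2d)\le G(2d'-2d).
\]
The other vector satisfies the same bound, and (a) follows from $\|\mathsf A\|\le C\omega$.

\emph{(b)} Let $\nu_R$ be the spectral measure of $\widehat{R(e_2)}=\mathsf A\widehat1$, multiplied by $e^{2(p_++p_-)}$. For $x_2\ge2$ and $w=w(x)$,
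\[
 \av{R(0)R(x)}=\int e^{-wp_+-\bar wp_-}\,\nu_R(dp).
\]
Rotation invariance and the analytic continuation just used show that $\zeta^4\int e^{-\zeta wp_+-\bar wp_-/\zeta}\,d\nu_R$ equals its value at $\zeta=1$, whenever $\zeta>0$ and $x_2>2\max\{\zeta,1/\zeta\}$. By uniqueness of Fourier--Laplace transforms,
\begin{equation}\label{eq:covariance}
 \int g(\zeta p_+,p_-/\zeta)\,d\nu_R=\zeta^{-4}\int g\,d\nu_R\qquad(g\ge0,\ \zeta>0).
\end{equation}
For $2\le r\le r'$, take $g=e^{-r(p_++p_-)}$ and $\zeta=r'/r$. The integrand on the left is at least $e^{-r'(p_++p_-)}$, so $\mathsf c_R(r')\le\mathsf c_R(r)$. Finally, $\mathsf c_R(2)=16\|\mathsf A\widehat1\|^2\le C\omega^2$.

\emph{(c)} Since $\av R=0$, we may center $\phi(y)\phi(z)$. Apply Cauchy--Schwarz for the reflection in the parallel line at distance $d$ from $x$, on the side of $y$ and $z$. The vector associated with $R$ has squared norm $(2d)^{-4}\mathsf c_R(2d)$. By \eqref{eq:leb}, the other vector has squared norm at most $2G(2d)^2$.

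\emph{(d)} Take $R=T_s$. By \eqref{eq:covariance}, $\nu_R(\{0\}\times[0,\zeta])$ is proportional to $\zeta^{-4}$. It is also nondecreasing in $\zeta$, so $\nu_R\{p_+=0\}=0$. On the open quadrant, $p_+^{-4}\nu_R$ is boost invariant. It is therefore the product of a measure in $p_+p_-$ and Lebesgue measure in $\log(p_+/p_-)$, and so is symmetric under $p_+\leftrightarrow p_-$.

Let $\Pi$ be the spectral projection onto $\{p_+\ge2p_-\}$, and put $I=\|\Pi\widehat{T_s(re_2/2)}\|^2$. Reflection of $x_1$ exchanges $T_s$ with $\overline{T_s}$ and $p_+$ with $p_-$. The symmetry above then gives
\[
 \bigl\|\Pi\widehat{\overline{T_s}(re_2/2)}\bigr\|^2=\int_{p_-\ge2p_+}e^{-r(p_++p_-)}\,d\nu_R\le\frac I{16}.
\]
Since $S_s=(\overline{T_s}-T_s)/4i$ is odd under $\Theta$, the triangle inequality yields
\[
 -\av{S_s(0)S_s(re_2)}=\bigl\|\widehat{S_s(re_2/2)}\bigr\|^2\ge\tfrac9{256}\,I .
\]
By \eqref{eq:covariance} with $\zeta=2$, and then by the symmetry again,
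\[
 I\ge\int_{p_+\ge4p_-}e^{-r(p_++p_-)}\,d\nu_R\ge16\int_{p_+\ge p_-}e^{-2r(p_++p_-)}\,d\nu_R\ge8\,(2r)^{-4}\,\mathsf c_{T_s}(2r).
\]
A quarter turn changes the sign of $S_s$ and replaces $e_2$ by $e_1$.
\end{proof}

Given $x,y,z$, let $d=\frac13\min\{|x-y|,|x-z|\}$. One of the two bisectors of the lines $xy$ and $xz$ is at distance at least $3d/\sqrt2>2d$ from both $y$ and $z$. For $d\ge1$, parts (a)--(c) therefore show that
\[
 \cT(x;y,z)=\lim_{s\downarrow0}\av{T_s(x)\phi(y)\phi(z)}
\]
exists, and that
\begin{equation}\label{eq:uniform}
 |\cT(x;y,z)|\le C\,\frac{G(2d)}{d^2},\qquad
 \bigl|\cT(x;y,z)-\av{T_s(x)\phi(y)\phi(z)}\bigr|\le Cs^{1/8}\,\frac{G(2d)}{d^2}.
\end{equation}

\subsection{The Ward identity}

\begin{proposition}\label{prop:ward}
Let $V$ be a smooth, compactly supported, divergence-free vector field. Let $y\ne z$, and suppose that $\nabla V=0$ on $B(y,4)\cup B(z,4)$. Then
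\begin{equation}\label{eq:ward}
 \bigl|(V(y)-V(z))\cdot\nabla G(y-z)\bigr|\le C\int|\nabla V(x)|\,|\cT(x;y,z)|\,dx .
\end{equation}
\end{proposition}

\begin{proof}
We follow the strategy of \cite[Section 2]{Duch}. Let $F=\phi(f)\phi(f')$, with $f,f'$ supported in small disjoint neighborhoods of $y,z$. Apply (F3) to $F\,V(x)\cdot\nabla\phi_s(x)$ with $h=h_x=\rho_s(\cdot-x)$, and integrate in $x$. Since $\nabla(\rho_s*\rho_s)(0)=0$,
\[
 \int\av{\partial_{h_x}F\ V\cdot\nabla\phi_s}\,dx
 =\int\av{F\,V\cdot\nabla\phi_s\,(1+\sigma-\Delta)\phi_s}\,dx
 +4\lambda\int\av{F\,V\cdot\nabla\phi_s\,(\rho_s*\wick{\phi^3})}\,dx .
\]
As $s\downarrow0$, the left side converges to $\iint f(y')f'(z')(V(y')-V(z'))\cdot\nabla G(y'-z')\,dy'dz'$. Since $\operatorname{div}V=0$, the first term on the right equals
\[
 \sum_{i,j}\int\partial_iV_j\,\av{F\,\partial_i\phi_s\,\partial_j\phi_s}\,dx
 =\int\Bigl(\partial_2V_2\operatorname{Re}\av{FT_s}-\tfrac12(\partial_1V_2+\partial_2V_1)\operatorname{Im}\av{FT_s}\Bigr)dx .
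\]

It remains to show that the cubic term tends to zero. By Lemma~\ref{lem:local} and Wick's theorem, $u_n(a)=\av{F\wick{\phi(a_1)\cdots\phi(a_n)}}$ is symmetric and $C^1$, and
\[
 \av{F\wick{\phi^3}(a)\,\phi(b)}=u_4(a,a,a,b)+3G_0(a-b)\,u_2(a,a).
\]
The contribution of $u_4$ converges to $\frac14\int V(x)\cdot\nabla[u_4(x,x,x,x)]\,dx=0$. The contribution of $u_2$ is
\[
 3\iint V(x)\cdot\bigl[\rho_s\nabla(\rho_s*G_0)\bigr](x-a)\,u_2(a,a)\,da\,dx .
\]
The field in brackets is radial, hence a gradient, so this integral vanishes. Let $s\downarrow0$ using \eqref{eq:uniform}, and then let $f,f'$ tend to point masses.
\end{proof}

\section{Comparison with the energy density}\label{sec:compare}

Let $\eta(u)=\exp(-1/(1-16|u|^2))$ for $|u|<\frac14$, and $\eta(u)=0$ otherwise. Define the \emph{Kac energy} and its radial two-point function by
\[
 \cE(x)=(\eta*\phi)(x)^2,\qquad\Gamma(|x|)=\av{\cE(0);\cE(x)}\ge0 .
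\]
We first bound the stress tensor by the gradient of $\cE$, and then bound $\cE$ by $\eps$. For a unit vector $n$, write $S_s^n=\partial_{n^\perp}\phi_s\,\partial_n\phi_s$.

\begin{proposition}\label{prop:reflect}
For each $s\le\frac18$ there is $K_s<\infty$ with the following properties. If $n\cdot y<n\cdot x$ and $n\cdot z<n\cdot x$, with $y,z$ at distance at least one from $x$, then
\begin{equation}\label{eq:reflect1}
 |\av{S_s^n(x)\phi(y)\phi(z)}|\le-K_s\,n\cdot\nabla_x\av{\cE(x);\phi(y)\phi(z)} .
\end{equation}
For $r\ge2$,
\begin{equation}\label{eq:reflect2}
 |\av{S_s(0)S_s(re_1)}|\le-K_s^2\,\Gamma'(r)/r .
\end{equation}
\end{proposition}

\begin{proof}
On $B(0,\frac18)$ we have $\eta\ge c$ and $|\partial_2\eta(u)|\ge c|u_2|$. Since $\rho_s$ is smooth and radial, there is $K$ with $|\partial_1\rho_s|\le K\eta$ and $|\partial_2\rho_s|\le K|\partial_2\eta|$. For $x$ on the line $\{x_2=0\}$, put
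\[
 X=K(\eta*\phi)(x),\qquad Y=K\,\partial_2(\eta*\phi)(x).
\]
The test functions of $X\pm\partial_1\phi_s(x)$ are even and nonnegative. Those of $Y\pm\partial_2\phi_s(x)$ are odd, and nonnegative on the upper half-plane. All four variables belong to $\mathcal K$, and hence so does
\[
 XY\pm S_s(x)=\tfrac12(X+\partial_1\phi_s)(Y\pm\partial_2\phi_s)+\tfrac12(X-\partial_1\phi_s)(Y\mp\partial_2\phi_s).
\]
With $K_s=K^2/2$, this says that
\begin{equation}\label{eq:cone}
 K_s\,\partial_2\cE(x)\pm S_s(x)\in\mathcal K .
\end{equation}

For \eqref{eq:reflect1}, apply a Euclidean motion so that $x=0$ and $n=-e_2$. Then $y,z$ lie in the upper half-plane. Multiply \eqref{eq:cone} by $\phi(y)\phi(z)$ and use \eqref{eq:mms}.

For \eqref{eq:reflect2}, multiply \eqref{eq:cone} at $x=0$ by \eqref{eq:cone} at $x'=re_1$. Add the two products with equal signs, and separately the two with opposite signs. By \eqref{eq:mms},
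\[
 |\av{S_s(x)S_s(x')}|\le K_s^2\,\partial_{x_2}\partial_{x_2'}\Gamma(|x-x'|)=-K_s^2\,\Gamma'(r)/r.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:harnack}
Let $F=\wick{\phi(y)\phi(z)}$, where $y,z$ are at distance at least $3$ from $x$ and may coincide. Then
\[
 \av{\cE(x);F}\le C\int_{B(x,2)}\av{\eps(u);F}\,du .
\]
\end{proposition}

\begin{proof}
By continuity we may assume $y\ne z$. The function $H(a,b)=\av{\wick{\phi(a)\phi(b)};F}$ is continuous and nonnegative on $B(x,2)^2$, and $H(a,a)=\av{\eps(a);F}$.

Apply Lemma~\ref{lem:ursell} to $A=\{a_1,a_2,a_3,b\}$. Subtract from both sides the three Wick contractions among the $a_i$, and let $a_i\to a\ne b$. Since $(G-G_0)(0)=\av{\eps(0)}$, this gives
\[
 \av{\wick{\phi^3}(a)\,\phi(b);F}\le3\av{\eps(0)}H(a,b)+3G(a-b)H(a,a).
\]
By (F3), $(1+\sigma-\Delta_a)H(a,b)=-4\lambda\av{\wick{\phi^3}(a)\,\phi(b);F}$. The contact term at $a=b$ cancels in the truncation, and the right side has only a logarithmic singularity. Choose $\kappa>0$ with $\kappa^2\ge1+\sigma+12\lambda\av{\eps(0)}$ for all $0\le t\le1$. Then
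\[
 (\kappa^2-\Delta_a)H(a,b)\ge-12\lambda\,G(a-b)\,H(a,a).
\]

For $0<\ell\le1$, use Green's representation for $\kappa^2-\Delta$ at the center of $B(b,\ell)$. The Poisson kernel is uniform, with total mass at least $c$. The Green function lies between $0$ and $\log(1/|a-b|)$. Hence
\[
 H(b,b)\ge\frac c\ell\int_{|a-b|=\ell}H(a,b)\,da-C\int_{B(b,1)}\log^2\frac2{|a-b|}\,H(a,a)\,da .
\]
Multiply by $\ell$, and integrate over $0<\ell\le1$ and $b\in B(x,\frac14)$. Since $\log^2$ is locally integrable,
\[
 \iint_{B(x,1/4)^2}H(a,b)\,da\,db\le C\int_{B(x,2)}H(a,a)\,da .
\]
The left side is at least $\av{\cE(x);F}$.
\end{proof}

\section{The critical estimates}\label{sec:critical}

\subsection{Lower bounds at a regular scale}

For $p\ge3$, call $r$ a \emph{$p$-regular scale} if
\begin{equation}\label{eq:regular}
 G(\ell)\le(2r/\ell)^p\,G(r)\quad(0<\ell\le r),\qquad -rG'(r)\ge G(r).
\end{equation}
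The first condition controls the errors in \eqref{eq:uniform}. The second gives a lower bound on the left side of \eqref{eq:ward}. In this subsection, constants may depend on $p$.

\begin{proposition}\label{prop:key}
There are $c,r_0>0$ such that, for every $p$-regular scale $r\ge r_0$,
\begin{align}
 \Gamma(\ell)&\ge c\,\ell^{-2}\qquad(2\le\ell\le cr),\label{eq:key1}\\
 \int_{\R^2}\av{\eps(x);\phi(0)\phi(re_1)}\,dx&\ge c\,r\,G(r).\label{eq:key2}
\end{align}
\end{proposition}

\begin{proof}
Put $y=0$, $z=re_1$ and $F=\phi(y)\phi(z)$.

\emph{Step 1: choice of the averaging range.} Fix a smooth divergence-free field $V_0$ that is supported in $B(0,\frac12)$ and equals $e_1$ on $B(0,\frac14)$. Apply Proposition~\ref{prop:ward} to $V_0(\cdot/r)$. Together with \eqref{eq:regular}, it gives
\[
 \int_D|\cT(x;y,z)|\,dx\ge c\,G(r),\qquad D=\{r/4\le|x|\le r/2\}.
\]
For $x\in D$, the quantity $d^{-2}G(2d)$ in \eqref{eq:uniform} is at most $Cr^{-2}G(r)$. Replacing $\cT$ by $\av{T_sF}$ therefore changes the integral by at most $Cs^{1/8}G(r)$. Removing the strip $|x_2|<\theta r$ changes it by at most $C\theta G(r)$. Fix $s$ and $\theta$ small, depending only on $p$ and $\lambda$. By symmetry in $x_2$,
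\begin{equation}\label{eq:Tlower}
 \int_{D_+}|\av{T_s(x)F}|\,dx\ge c\,G(r),\qquad D_+=D\cap\{x_2\ge\theta r\}.
\end{equation}
From now on $s$ and $\theta$ are fixed, and $r_0=16/\theta$.

\emph{Step 2: proof of \eqref{eq:key1}.} For $x\in D_+$, the points $y,z$ lie at least $\theta r$ below the horizontal line through $x$. Proposition~\ref{prop:boost}(c) and \eqref{eq:regular} give
\[
 |\av{T_s(x)F}|\le C\,\mathsf c_{T_s}(\theta r)^{1/2}\,r^{-2}\,G(r).
\]
Comparison with \eqref{eq:Tlower} shows that $\mathsf c_{T_s}(\theta r)\ge c$. By Proposition~\ref{prop:boost}(b), the same bound holds on all of $[2,\theta r]$. Proposition~\ref{prop:boost}(d) and \eqref{eq:reflect2} now give
\[
 -\Gamma'(\ell)\ge c\,\ell^{-3},\qquad2\le\ell\le\theta r/2 .
\]
Integrate from $\ell$ to $2\ell$ and use $\Gamma\ge0$.

\emph{Step 3: proof of \eqref{eq:key2}.} Consider $n=e_2$ and $n=(-\sin\theta,\cos\theta)$. Up to factors $\pm\frac12$, the two numbers $\av{S_s^n(x)F}$ are the components of the complex number $\av{T_s(x)F}$ in two directions at angle $2\theta$. By \eqref{eq:Tlower}, one of these two choices of $n$ satisfies
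\[
 \int_{D_+}|\av{S_s^n(x)F}|\,dx\ge c\,G(r).
\]
For either choice, $n\cdot y\le0$, $n\cdot z\le0$ and $D_+\subset\{n\cdot x\ge\theta r/2\}$.

Let $\Psi(a,b)=\av{\cE(an+bn^\perp);F}\ge0$. By \eqref{eq:reflect1}, for $\theta r/4\le a\le\theta r/2$,
\[
 K_s\Psi(a,b)\ge\int_{\theta r/2}^\infty|\av{S_s^n(a'n+bn^\perp)F}|\,da' .
\]
Integrating over these $a$ and over $b\in\R$ gives
\[
 \int_{\theta r/4\le n\cdot x\le\theta r/2}\av{\cE(x);F}\,dx\ge c\,r\,G(r).
\]
This strip is at distance at least $4$ from $y$ and $z$, so Proposition~\ref{prop:harnack} yields \eqref{eq:key2}.
\end{proof}

We next show that large regular scales exist. For $t>0$, the function $G$ decays exponentially, so we may define
\[
 \chi_p=\int_0^\infty\ell^{p-2}G(\ell)\,d\ell,\qquad M_p=\max_{\ell>0}\ell^pG(\ell).
\]
Note that $\chi=2\pi\chi_3$. Let $r_*$ be a point where the maximum is attained.

\begin{lemma}\label{lem:scales}
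Every $r\in[r_*/2,r_*]$ is $p$-regular. For all small $t>0$,
\[
 M_p\ge c\,\chi_p^{p/(p-1)},\qquad r_*\ge c\,t^{-1/(p-1)} .
\]
\end{lemma}

\begin{proof}
For such $r$ we have $G(\ell)\le(r_*/\ell)^pG(r_*)\le(2r/\ell)^pG(r)$. Log-convexity gives
\[
 -G'(r)/G(r)\ge-G'(r_*)/G(r_*)=p/r_*\ge1/r .
\]
For $L\ge1$, splitting the integral at $L$ gives $\chi_p\le CL^{p-1}+M_p/L$. Taking $L=(1+M_p)^{1/p}$, we obtain $\chi_p\le C(1+M_p)^{1-1/p}$. On the other hand, $\chi_p\ge\chi_3-C\ge c/t$ for small $t$, by \eqref{eq:chi-lower}. This proves the bound on $M_p$ and shows that $M_p\to\infty$ as $t\downarrow0$. Hence $r_*\ge1$ for small $t$, and $r_*^p=M_p/G(r_*)\ge cM_p\ge c\,t^{-p/(p-1)}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
Take $p=3$. For small $t>0$, Lemma~\ref{lem:scales} and \eqref{eq:key1} give $\Gamma(\ell)\ge c\ell^{-2}$ for $2\le\ell\le ct^{-1/2}$. By right-continuity in $\sigma$, the bound holds at $t=0$ for all $\ell\ge2$. For $\ell\ge6$, two applications of Proposition~\ref{prop:harnack} give
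\[
 \Gamma(\ell)\le C\int_{B(0,2)}\int_{B(\ell e_1,2)}\av{\eps(u);\eps(u')}\,du'\,du\le C\av{\eps(0);\eps((\ell-5)e_1)},
\]
because the energy correlation is radial and nonincreasing. Taking $\ell=|x|+5$ proves \eqref{eq:energy} for small $t$. For the remaining $t$, the range of $x$ is empty once $c$ is small enough.

Integrating \eqref{eq:energy} in $x$ gives the bounds on $\mathcal C$. The second bound in \eqref{eq:heat} then follows from \eqref{eq:deriv} with $F=\eps(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
\emph{Moments.} Fix $p\ge3$. For small $t$, Lemma~\ref{lem:scales} allows us to apply \eqref{eq:key2} at every $r\in[r_*/2,r_*]$. Thus
\[
 \int_0^\infty r^{p-2}\int_{\R^2}\av{\eps(x);\phi(0)\phi(re_1)}\,dx\,dr\ge c\int_{r_*/2}^{r_*}r^{p-1}G(r)\,dr\ge cM_p\ge c\,\chi_p^{p/(p-1)} .
\]
By \eqref{eq:deriv}, the monotone function $\chi_p$ satisfies $-\partial_t\chi_p\ge c\chi_p^{p/(p-1)}$ for almost every small $t$. The positive nondecreasing function $\chi_p^{-1/(p-1)}$ therefore has derivative at least $c$ at those $t$. It follows that $\chi_p\le C_pt^{-(p-1)}$ for small $t$, and then for all $t\le1$ by monotonicity. The case $p=3$ is the bound on $\chi$. Since $\chi_{p+1}\ge r^pG(r)/p$, we also obtain
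\begin{equation}\label{eq:poly}
 G(r)\le C_p(tr)^{-p}\qquad(p\ge2).
\end{equation}

\emph{A finite-size criterion.} Put $q=67$ and $Q(r)=\sup_{\ell\ge r}\ell^qG(\ell)$. We claim that
\begin{equation}\label{eq:doubling}
 Q(r)\le C_1\,Q(r/2)^2\qquad(r\ge11).
\end{equation}
By log-convexity, and monotonicity in $\sigma$,
\begin{equation}\label{eq:shift}
 G(\ell)/G(\ell+1)\le G(1)/G(2)\le C\qquad(\ell\ge1).
\end{equation}
Let $L\ge5$, $y=(0,-L)$, $z=(1,L)$ and $\ell=|y-z|$. Let $V=g(x_2)e_1$, where $g$ is smooth, vanishes for $x_2\le-1$, and equals one for $x_2\ge1$. Cut off the stream function of $V$ smoothly on $N\le|x|\le2N$, and apply Proposition~\ref{prop:ward}. The additional terms in the gradient are $O(1/N)$, and $\cT=O(N^{-2})$ on that annulus by \eqref{eq:uniform}. Letting $N\to\infty$ gives
\begin{equation}\label{eq:strip}
 -G'(\ell)/\ell\le C\int_{|x_2|\le1}|\cT(x;y,z)|\,dx .
\end{equation}

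For $x$ in this strip, estimate $\cT-\av{T_s\phi(y)\phi(z)}$ by Proposition~\ref{prop:boost}(a) with $d=1$ and $d'=L-1$. Estimate $\av{T_s\phi(y)\phi(z)}$ by \eqref{eq:leb}, using $\av{T_s}=0$ and $\|\nabla\rho_s\|_1\le C/s$. With \eqref{eq:shift}, for every $s\le\frac18$ we obtain
\begin{align*}
 |\cT(x;y,z)|&\le Cs^{1/8}G(\ell)+Cs^{-2}\,G(|x-y|+2)\,G(|x-z|+2)\\
 &\le Cs^{1/8}G(\ell)+Cs^{-2}(L+|x_1|)^{-2q}\,Q(\ell/2)^2 .
\end{align*}
Choose $s^{1/8}=\kappa L^{-2}(1+|x_1|)^{-2}$ with a small constant $\kappa$. Then $s^{-2}\le\kappa^{-16}(L+|x_1|)^{64}$. Since $65-2q=-q-2$, \eqref{eq:strip} becomes
\[
 -\ell G'(\ell)\le C\kappa\,G(\ell)+C\kappa^{-16}\ell^{-q}\,Q(\ell/2)^2 .
\]
Fix $\kappa$ with $C\kappa\le1$. Then $-(\ell G)'\le C\ell^{-q}Q(\ell/2)^2$. Integration from $r$ to $\infty$ gives $r^qG(r)\le CQ(r/2)^2$ for $r\ge11$. Since $Q$ is nonincreasing, \eqref{eq:doubling} follows.

\emph{Exponential decay.} For $p>q$, \eqref{eq:poly} gives $Q(r)\le C_pt^{-p}r^{q-p}$. Hence $C_1Q(r_t)\le e^{-1}$ at $r_t=C_p'\,t^{-p/(p-q)}$, for a suitable $C_p'\ge11$. Iterating \eqref{eq:doubling} gives $C_1Q(2^nr_t)\le e^{-2^n}$ for all $n$. Therefore
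\[
 m(\sigma_c+t)\ge1/r_t=c_p\,t^{p/(p-q)} .
\]
Choosing $p$ with $p/(p-q)\le1+\delta$ completes the proof.
\end{proof}

\end{document}
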